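\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\p}{\mathbb P}
\newcommand{\pc}{\mathbb P_{\beta_c}}
\newcommand{\one}{\mathbf 1}
\newcommand{\con}{\leftrightarrow}
\newcommand{\ncon}{\nleftrightarrow}
\newcommand{\eps}{\varepsilon}
\allowdisplaybreaks

\title{Critical exponents for long-range percolation\\ beyond the isoperimetric bound}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Join each pair $x,y\in\Z^d$ independently with probability $1-e^{-\beta J(x,y)}$, where $J(x,y)\le C\|x-y\|^{-d-\alpha}$. The lower bounds of B\"aumler and Berger on the critical exponents $\delta$ and $2-\eta$ stop growing at $\alpha=1$. We prove that
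\[
2-\eta\ \ge\ \alpha\wedge\frac d3\wedge 2
\]
whenever this exponent exists. For $d\ge6$ this is the conjectured value for every $\alpha$. We also prove that the triangle condition fails for $d\le5$ and $\alpha\ge d/3$. Both results include nearest-neighbor percolation. Finally, for $J(x,y)=\|x-y\|^{-d-\alpha}$, $d\in\{3,4,5\}$ and $\alpha$ in an interval to the right of $d/3$, we prove that both exponents exist and that $\delta=\frac{d+\alpha}{d-\alpha}$ and $2-\eta=\alpha$.
\end{abstract}

\tableofcontents

\section{Introduction}

Let $J:\Z^d\times\Z^d\to[0,\infty)$ be a symmetric, translation invariant kernel, and fix a norm $\|\cdot\|$ on $\R^d$. Under the measure $\p_\beta$, the edges $\{x,y\}$ are open independently, with probabilities $1-e^{-\beta J(x,y)}$. We write $x\con y$ if an open path joins $x$ to $y$, and $K_x$ for the cluster of $x$. The critical parameter is $\beta_c=\inf\{\beta:\p_\beta(|K_0|=\infty)>0\}$. Throughout the paper, $\beta_c<\infty$ and
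\begin{equation}\label{eq:J}
J(x,y)\le C_1\|x-y\|^{-d-\alpha}
\end{equation}
for some $\alpha>0$ and $C_1<\infty$. A kernel of finite range satisfies this for every $\alpha$. The exponents $\delta$ and $\eta$ are defined, when they exist, by
\[
\pc(|K_0|\ge n)=n^{-1/\delta+o(1)},\qquad \tau(x):=\pc(0\con x)=\|x\|^{-d+2-\eta+o(1)} .
\]
Their mean-field values are $\delta=2$ and $2-\eta=\alpha\wedge2$. The usual criterion for mean-field behavior is the triangle condition $\nabla(0)<\infty$ of Aizenman and Newman \cite{AN}, where $\nabla=\tau*\tau*\tau$.

B\"aumler and Berger \cite{BB} deduced from \eqref{eq:J} that, if the exponents exist,
\begin{equation}\label{eq:BB}
\delta\ge\frac{d+(\alpha\wedge1)}{d-(\alpha\wedge1)}\qquad\text{and}\qquad 2-\eta\ge\alpha\wedge1 .
\end{equation}
Their proof counts the edges that leave a box. For $\alpha>1$ most of these edges are short, so the bounds no longer improve with $\alpha$. For $d\ge2$, no change in the critical behavior is expected at $\alpha=1$.

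\paragraph*{Our results}
The first theorem determines both exponents in a range where $\alpha>1$ and the model is below its upper critical dimension. It does not assume that they exist. The symbol $\asymp$ denotes equality up to positive constant factors.

\begin{theorem}\label{thm:delta}
Let $d\in\{3,4,5\}$. There exists $\eps>0$, depending only on $d$ and the norm, such that for $\frac d3<\alpha<\frac d3+\eps$ and $J(x,y)=\|x-y\|^{-d-\alpha}$,
\[
\pc(|K_0|\ge n)\asymp n^{-\frac{d-\alpha}{d+\alpha}}\qquad\text{and}\qquad \pc(0\con x)\asymp\|x\|^{-d+\alpha}
\]
for $n\ge1$ and $x\ne0$. In particular, $\delta=\frac{d+\alpha}{d-\alpha}>2$ and $2-\eta=\alpha$.
\end{theorem}

Theorem \ref{thm:delta} follows from Proposition \ref{prop:CL}, which verifies the hypothesis of a conditional theorem of Hutchcroft \cite{HII}. To our knowledge, this is the first computation of a non-mean-field value of $\delta$ for translation invariant Bernoulli percolation on $\Z^d$ with $d\ge3$. The other two theorems need nothing beyond \eqref{eq:J}.

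\begin{theorem}\label{thm:eta}
For all $d\ge1$ and $\alpha>0$,
\[
d+\limsup_{x\to\infty}\frac{\log\pc(0\con x)}{\log\|x\|}\ \ge\ \alpha\wedge\frac d3\wedge2 .
\]
In particular, $2-\eta\ge\alpha\wedge\frac d3\wedge2$ if the exponent exists.
\end{theorem}

This improves \eqref{eq:BB} whenever $d\ge4$ and $\alpha>1$. For $d\ge6$ it gives the conjectured value $\alpha\wedge2$, with no spread-out assumption. For the nearest-neighbor model it gives $\eta\le\frac23$ for $d=4$, $\eta\le\frac13$ for $d=5$, and $\eta\le0$ for $d\ge6$.

\begin{theorem}\label{thm:triangle}
If $d\le5$ and $\alpha\ge d/3$, then $\nabla(0)=\infty$. In particular, nearest-neighbor percolation does not satisfy the triangle condition in any dimension $2\le d\le5$.
\end{theorem}

Neither hypothesis can be weakened. The triangle condition holds for power-law kernels with $\alpha<\frac d3\wedge2$ \cite{HI,HII}, and for spread-out kernels with $d=6$ and $\alpha=2$ \cite{CS}. Theorems \ref{thm:eta} and \ref{thm:triangle} both follow from Proposition \ref{prop:twopoint}.

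Our main tool for these two theorems is a \emph{soft wall}: we weaken the edges of a half-space slightly instead of cutting them at the boundary of a box. Under the triangle condition, the expected cluster size at the wall is at most a constant times the geometric mean of its values on the two sides. The square root in this mean replaces $\alpha\wedge1$ by $\alpha\wedge2$. For Theorem \ref{thm:delta} we add the edges scale by scale and show that the interaction between clusters, once weak, stays weak.

\paragraph*{Related work}
The prediction of Sak \cite{Sak} is that $2-\eta=\alpha\wedge\alpha_c(d)$, where $\alpha_c(d)$ is the value of $2-\eta$ in the short-range model. One also expects $\delta=\frac{d+\alpha}{d-\alpha}$ for $\frac d3\le\alpha\le\alpha_c(d)$. Numerically, $\alpha_c(d)$ is slightly larger than $2$ for $d=3,4,5$; see \cite{HII}. Our lower bound on $2-\eta$ thus reaches the prediction for $d\ge6$, but we do not prove the full prediction for $d=3,4,5$, and our $\eps$ is not explicit. We do not improve \eqref{eq:BB} for $d=2$.

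For power-law kernels, Hutchcroft proved $2-\eta\le\alpha$ \cite{Hsharp}, and then $\tau(x)\asymp\|x\|^{-d+\alpha}$ for $\alpha<1$ \cite{Hpoint}. In \cite{HI,HII,HIII} he determined both exponents under a correlation length condition, which he verified for $\alpha<1$, and for $\alpha\le d/3$ with $\alpha<2$. Theorem \ref{thm:delta} builds on his analysis at $\alpha=d/3$. Slade \cite{Slade} treated the corresponding regime for the $O(n)$ model by other methods.

For nearest-neighbor percolation, $\eta=0$ is known for $d\ge11$ \cite{HS,FH}. Chayes and Chayes \cite{CC} and Tasaki \cite{Tasaki} showed that the exponents cannot all take their mean-field values when $d<6$. This does not exclude the triangle condition unless one also controls a spatial exponent, which is what Proposition \ref{prop:twopoint} does. Guo, Li and Zeng \cite{GLZ1} recently bounded the one-arm probability from below by $cn^{-d/3}$; this alone gives no lower bound on $\tau$. On $\Z^3$ they prove hyperscaling and, using a companion paper in preparation, strict improvements of both bounds in \eqref{eq:BB} \cite{GLZ2}. Panis and Schapira \cite{PS} reverse the Simon--Lieb inequality for $d>6$, assuming the mean-field two-point estimate. For the Ising model, bounds analogous to Theorem \ref{thm:eta} are due to Duminil-Copin and Panis \cite{DP}, who use random currents.

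\section{Proofs}

Rescale the norm so that $\|x\|\ge\|x\|_\infty$, and let $B_n=\{x\in\Z^d:\|x\|\le n\}$. We first state the results of Hutchcroft that are used for Theorem \ref{thm:delta}. For $J(x,y)=\|x-y\|^{-d-\alpha}$, let $\p_{\beta,r}$ be the model with the truncated kernel
\[
J_r(x,y)=\big(\|x-y\|^{-d-\alpha}-r^{-d-\alpha}\big)^+\qquad(x\neq y).
\]
The \emph{correlation length condition} requires that for each $p>0$ there is a constant $C(p)$ with
\begin{equation}\label{eq:CL}\tag{CL}
\sum_x\|x\|^p\,\p_{\beta_c,r}(0\con x)\le C(p)\,r^p\,\E_{\beta_c,r}|K_0|\qquad\text{for all }r\ge1 .
\end{equation}

\begin{theorem}[Hutchcroft \cite{HII,HIII}]\label{thm:H}
Let $J(x,y)=\|x-y\|^{-d-\alpha}$.
\begin{enumerate}
\item[(a)] If $d<3\alpha$ and \eqref{eq:CL} holds, then both estimates in Theorem \ref{thm:delta} hold.
\item[(b)] If $d=3\alpha<6$, then \eqref{eq:CL} holds, $\tau(x)\asymp\|x\|^{-2d/3}$, and for distinct $0,x,y$,
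\[
\pc(x,y\in K_0)\asymp\frac{(\|x\|\,\|y\|\,\|x-y\|)^{-d/3}}{\sqrt{\log(1+\min\{\|x\|,\|y\|,\|x-y\|\})}} .
\]
\end{enumerate}
\end{theorem}

Next we collect some standard facts. For symmetric weights $W$, let $\p_W$ be the measure under which $\{x,y\}$ is open with probability $1-e^{-W(x,y)}$. Put
\[
\tau_W(x,y)=\p_W(x\con y),\qquad \Pi_W(u,v)=\E_W\big[|K_u|\,|K_v|\,\one\{u\ncon v\}\big].
\]
If $W$ is translation invariant, then $\tau_W(0,x)$ is even in $x$, and we write
\[
|W|=\sum_xW(0,x),\qquad\chi_W=\E_W|K_0|,\qquad \chi_W(\lambda)=\max_{1\le i\le d}\sum_x\tau_W(0,x)e^{\lambda x_i}.
\]
Markov's inequality gives
\begin{equation}\label{eq:tail}
\E_W|K_0\setminus B_n|\le2d\,\chi_W(\lambda)\,e^{-c\lambda n}.
\end{equation}

If $W'=W+\Delta$ with $\Delta\ge0$, we obtain $\p_{W'}$ from $\p_W$ by adding independent \emph{new} edges with weights $\Delta$. Cutting a path at its first new edge, or at all of them, the BK inequality gives the entrywise matrix bounds
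\begin{equation}\label{eq:res}
\tau_{W'}\le\tau_W+\tau_W\Delta\tau_{W'},\qquad \tau_{W'}\le\sum_{k\ge0}(\tau_W\Delta)^k\tau_W .
\end{equation}
The expected cluster size is finite for $\beta<\beta_c$ and infinite at $\beta_c$ \cite{AB,AN,DT}. So \eqref{eq:res} implies
\begin{equation}\label{eq:mf}
\chi_W\,|\beta_cJ-W|\ge1\qquad\text{for translation invariant }W\le\beta_cJ,\ W\neq\beta_cJ.
\end{equation}
The tree-graph inequalities \cite{AN} state that
\begin{equation}\label{eq:tree}
\p_W(y,z\in K_x)\le\sum_w\tau_W(x,w)\tau_W(w,y)\tau_W(w,z),\qquad \E_W|K_0|^p\le(2p-3)!!\,\chi_W^{2p-1},
\end{equation}
the second for translation invariant $W$. If such a $W$ has range at most $r$ and $2\lambda r\chi_W^2<1$, then summing the exponential series gives
\begin{equation}\label{eq:crude}
\chi_W(\lambda)\le\E_W\big[|K_0|e^{\lambda r|K_0|}\big]\le\chi_W\,(1-2\lambda r\chi_W^2)^{-1/2}.
\end{equation}
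The function $\chi_W$ is lower semicontinuous in $W(0,\cdot)\in\ell^1$. By \eqref{eq:res} and \eqref{eq:tree}, the set where it is finite is open, and all moments of $|K_0|$ are continuous there.

Finally, weights $W^\theta$ that increase with $\theta$ can be coupled by letting copies of $\{u,v\}$ arrive as a Poisson process of intensity $\partial_\theta W^\theta(u,v)\,d\theta$. As long as the clusters are finite, the Mecke formula gives Russo's formula in the form
\begin{equation}\label{eq:russo}
\E_{W^{\theta_2}}|K_0|-\E_{W^{\theta_1}}|K_0|=\int_{\theta_1}^{\theta_2}\sum_{u,v}\partial_\theta W^\theta(u,v)\,\E_{W^\theta}\big[\one\{0\in K_u\}\,|K_v|\,\one\{u\ncon v\}\big]\,d\theta .
\end{equation}

\subsection{The cluster size at a soft wall}\label{sec:wall}

The first lemma is the argument of Aizenman and Newman \cite{AN}. We need it without translation invariance, so we include the proof.

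\begin{lemma}\label{lem:AN}
Suppose that $h_W(u):=\E_W|K_u|$ is bounded. Then
\begin{equation}\label{eq:AN}
\Pi_W(u,v)\ge h_W(u)h_W(v)-\sum_{w,z}\tau_W(u,w)\,h_W(w)\,\tau_W(w,z)\,h_W(z)\,\tau_W(z,v).
\end{equation}
If each edge of a self-avoiding path $u_0,\dots,u_m$ is open with probability at least $p$, then
\begin{equation}\label{eq:surgery}
\Pi_W(u_0,u_m)\le p^{-m}\sum_{i=0}^{m-1}\Pi_W(u_i,u_{i+1}).
\end{equation}
\end{lemma}

\begin{proof}
Given $K_u=S$, the expectation of $|K_v|\one\{u\ncon v\}$ equals $\sum_y\p_W(v\con y\text{ off }S)$. By the BK inequality, this is at least $h_W(v)-\sum_{z\in S}\tau_W(v,z)h_W(z)$. Multiply by $|K_u|$ and take expectations. Since $\E_W[|K_u|\one\{z\in K_u\}]\le\sum_w\tau_W(u,w)h_W(w)\tau_W(w,z)$ by \eqref{eq:tree}, we get \eqref{eq:AN}.

Now suppose $x\con u_0$, $y\con u_m$ and $x\ncon y$, and open the edges of the path in order. If $\{u_i,u_{i+1}\}$ is the edge that first joins $x$ to $y$, then just before this step $x\con u_i$, $y\con u_{i+1}$ and $u_i\ncon u_{i+1}$. The configuration with the first $i$ edges forced open has density at most $p^{-m}$ with respect to $\p_W$. Summing over $i,x,y$ gives \eqref{eq:surgery}.
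\end{proof}

In this subsection and the next we assume the triangle condition. It implies that $\nabla$ is finite and that $\nabla(x)\to0$ as $x\to\infty$ \cite{BA,Kozma}. Fix $a\ne0$ with $J(0,a)>0$ and an integer $m\ge1$ with $\nabla(ma)\le\frac1{324}$. Put $p=1-e^{-\beta_cJ(0,a)/2}$.

For $\beta_c/2\le\beta<\beta_c$, Lemma \ref{lem:AN} gives $\Pi_{\beta J}(0,a)\ge\frac{p^m}{2m}\chi_{\beta J}^2$. Thus $\partial_\beta\chi_{\beta J}\ge c\chi_{\beta J}^2$ by \eqref{eq:russo}, and hence $\chi_{\beta J}\le C/(\beta_c-\beta)$. For $0<t\le\frac12$ define
\[
W_t(x,y)=(1-t)\beta_cJ(x,y)\,\one\{\|x-y\|\le t^{-1/\alpha}\},
\]
and abbreviate $\tau_t=\tau_{W_t}$ and $\chi_t=\chi_{W_t}$. By \eqref{eq:J}, \eqref{eq:mf} and the last bound, there is a constant $A$ with
\begin{equation}\label{eq:A}
|\beta_cJ-W_t|\le At\qquad\text{and}\qquad A^{-1}\le t\chi_t\le A .
\end{equation}

Let $q\ge2$, $s=t/q^2$ and $\ell\ge s^{-1/\alpha}$. Unless indicated, constants do not depend on $q,t,\ell$. The weights $\Delta=W_s-W_t$ have range at most $\ell$, and $|\Delta|\le At$. The soft wall is given by
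\[
W^\theta(u,v)=W_s(u,v)-f\Big(\theta+\frac{u_1+v_1}2\Big)\Delta(u,v),\qquad f(k)=1\wedge e^{-k/\ell},\qquad\theta\in\R .
\]
These weights increase with $\theta$, lie between $W_t$ and $W_s$, and satisfy
\begin{equation}\label{eq:shift}
W^\theta(u+x,v+x)=W^{\theta+x_1}(u,v).
\end{equation}
So $h(\theta):=\E_{W^\theta}|K_0|$ is nondecreasing, $\chi_t\le h\le\chi_s$, and $\E_{W^\theta}|K_u|=h(\theta+u_1)$.

The next lemma says that $h(0)\le C\sqrt{\chi_s\chi_t}$. It is a smoothed version of cutting a path at its lowest point, as in the Wiener--Hopf factorization and in \cite{HW}.

\begin{lemma}\label{lem:wall}
There is a constant $C_2$ such that for each $q\ge2$, all $t\le t_0(q)$ and all $\ell\ge s^{-1/\alpha}$,
\[
h(\theta)\le C_2\,\frac qt\,e^{\theta/(2\ell)}\qquad\text{for all }\theta\ge0 .
\]
\end{lemma}

\begin{proof}
Write $\Pi_\theta=\Pi_{W^\theta}$. Apply \eqref{eq:russo} on all of $\R$ and keep only the terms with $v=u+a$. In the term indexed by $u$, translate by $-u$ using \eqref{eq:shift}, and take $\theta+u_1$ as the new integration variable. Since $\sum_u\one\{-u\in K_0\}=|K_0|$, we obtain
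\begin{equation}\label{eq:WH}
\chi_s\ge\int_\R\partial_\theta W^\theta(0,a)\,\Pi_\theta(0,a)\,d\theta .
\end{equation}

Let $H=\sup_{\theta\ge0}h(\theta)e^{-\theta/(2\ell)}$. Choose $\theta_*\ge0$ such that $h_*:=h(\theta_*)\ge\frac12He^{\theta_*/(2\ell)}$. Then
\[
h_*\le h\le2e^{3/2}h_*\le9h_*\quad\text{on }[\theta_*,\theta_*+3\ell],\qquad h\le\chi_s\le A^2q^2h_*\quad\text{on }\R .
\]
Let $\gamma(\ell)$ be the sum of $\tau(w)\tau(z-w)\tau(ma-z)$ over all $(w,z)\notin B_\ell\times B_\ell$. It is the tail of a convergent series, so it tends to $0$ as $\ell\to\infty$. As $\ell\ge t^{-1/\alpha}$, we can choose $t_0(q)$ so that $t\le t_0(q)$ implies $t^{-1/\alpha}\ge2m\|a\|$ and $A^4q^4\gamma(\ell)\le\frac14$. For $\theta\in[\theta_*+\ell,\theta_*+2\ell]$, inequality \eqref{eq:AN} then gives
\[
\Pi_\theta(0,ma)\ge h_*^2\big(1-81\,\nabla(ma)-A^4q^4\gamma(\ell)\big)\ge\tfrac12h_*^2 .
\]
By \eqref{eq:surgery} and \eqref{eq:shift}, it follows that $\sum_{i<m}\Pi_{\theta+ia_1}(0,a)\ge\frac12p^mh_*^2$. Integrating over these $\theta$,
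\[
\int_{\theta_*+\ell/2}^{\theta_*+5\ell/2}\Pi_\theta(0,a)\,d\theta\ge\frac{p^m}{2m}\,\ell\,h_*^2 .
\]
On this interval $\partial_\theta W^\theta(0,a)\ge\Delta(0,a)\,\ell^{-1}e^{-3-\theta_*/\ell}$, and $\Delta(0,a)\ge\frac t2\beta_cJ(0,a)$. So \eqref{eq:WH} yields
\[
Aq^2/t\ge\chi_s\ge c\,t\,h_*^2\,e^{-\theta_*/\ell}\ge c\,t\,H^2/4 .\qedhere
\]
\end{proof}

\subsection{Exit bounds in expectation}

We now bound the expected number of edges that the wall removes from the boundary of a cluster, averaged over the distance to the wall. This follows the averaging over boxes in \cite{BB}, which in turn rests on the criterion of \cite{DT}. Define
\[
L(t)=\inf\{L\ge1:\chi_t(1/L)\le2\chi_t\}.
\]
This is finite by \eqref{eq:crude}, and the infimum is attained by monotone convergence.

\begin{lemma}\label{lem:exit}
There is a constant $C_3$ such that for all $q\ge2$, $t\le t_0(q)$ and $s=t/q^2$,
\[
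L(s)\le C_3\,q\,\max\{L(t),s^{-1/\alpha}\}.
\]
\end{lemma}

\begin{proof}
Take $\ell=\max\{L(t),s^{-1/\alpha}\}$. We treat the first coordinate; for the others, orient the wall accordingly. Let $\mathbf e$ be the first unit vector, $G=\tau_{W^0}$, and $g(j)=\sum_{x:x_1\ge1}G(j\mathbf e,x)$.

For $j\ge0$, Lemma \ref{lem:wall} gives $g(j)\le h(j)\le C_2qt^{-1}e^{j/(2\ell)}$. For $j<0$ we use $G\le\tau_t+\tau_t(W^0-W_t)G$. The weight $(W^0-W_t)(u,v)$ vanishes unless $u_1\ge-\ell$, so
\begin{align*}
g(j)&\le\sum_{x:x_1\ge1}\tau_t(j\mathbf e,x)+At\sum_{u:u_1\ge-\ell}\tau_t(j\mathbf e,u)\,h(u_1+\ell)\\
&\le Cq\sum_u\tau_t(j\mathbf e,u)\,e^{u_1/\ell}\le Cq\,e^{j/\ell}\chi_t(1/\ell)\le C'qt^{-1}e^{j/\ell}.
\end{align*}
Write $j^-=\max\{-j,0\}$. For each integer $N\ge2\ell$, the two bounds give
\begin{equation}\label{eq:Sigma}
\Sigma:=\sum_{j\in\Z}f(j)\,e^{j^-/N}g(j)\le Cqt^{-1}\sum_{j\in\Z}e^{-|j|/(2\ell)}\le C'q\ell/t .
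\end{equation}

Fix $T<\infty$, and put $F(z)=e^{z/N}\wedge T$ and $\Xi=\sum_y\tau_s(0,y)F(-y_1)<\infty$. For $1\le k\le N$ we have
\[
F(k-y_1)\le e^{1+y_1^-/N}\qquad\text{and}\qquad F(k-y_1)\le e^{1+v_1^-/N}F(v_1-y_1).
\]
Also $\tau_s\le G+G(W_s-W^0)\tau_s$ and $(W_s-W^0)(u,v)\le2f(u_1)\Delta(u,v)$. Since $\Delta$ has range at most $\ell$,
\[
\Xi=\sum_y\tau_s(k\mathbf e,y)F(k-y_1)\le\sum_yG(k\mathbf e,y)\,e^{1+y_1^-/N}+Ct\,\Xi\sum_uG(k\mathbf e,u)f(u_1)\,e^{u_1^-/N}.
\]
The function $G$ is symmetric and invariant under translations parallel to the wall. Therefore $\sum_{k=1}^N\sum_{u:u_1=j}G(k\mathbf e,u)\le g(j)$, and averaging over $k$ gives
\[
\Xi\le e\chi_s+e\,\Sigma/N+Ct\,\Xi\,\Sigma/N .
\]
Take $N=\lceil C''q\ell\rceil$ with $C''$ large. By \eqref{eq:Sigma}, the last term is at most $\Xi/2$, and $\Sigma/N\le1/t\le A\chi_s$. Hence $\Xi\le2e(1+A)\chi_s$. Letting $T\to\infty$ shows that $\chi_s(1/N)\le2e(1+A)\chi_s$. By Jensen's inequality, $L(s)\le N\log_2(2e(1+A))$.
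\end{proof}

\subsection{Moments of the cluster size in the truncated model}\label{sec:moments}

We turn to the estimates for Theorem \ref{thm:delta} and drop the triangle condition. In this subsection and the next, $d\in\{3,4,5\}$ and $J(x,y)=\|x-y\|^{-d-\alpha}$. Let $\alpha_0=d/3$, and let $\beta_0$ be the critical parameter at $\alpha_0$. We restrict to
\[
\alpha_0\le\alpha\le\alpha_0+\tfrac16,\qquad\beta_-\le\beta\le\beta_0+1,
\]
where $\beta_->0$ satisfies $\beta_-|J|\le\frac12$ for all these $\alpha$. Note that $1\le\alpha\le\frac{11}6$. All constants are uniform over these parameters. We fix $r_1$ with $B_{r_1}\ne\{0\}$ and consider only $r\ge r_1$.

Write $\E_r=\E_{\beta,r}$. From now on $\tau_r$, $\chi_r$, $\chi_r(\lambda)$ and $\Pi_r$ refer to the weights $\beta J_r$. Put $m_k(r)=\E_r|K_0|^k$ and $t_r=\beta|J-J_r|\asymp r^{-\alpha}$. We follow the three normalized moments
\[
X_r=t_r\chi_r,\qquad Y_r=\frac{t_r^3\,m_2(r)^2}{r^d},\qquad Z_r=\frac{t_r^2\,m_3(r)}{r^d}.
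\]
They increase with $\beta$, and $Y_r\le X_rZ_r$ by Cauchy--Schwarz. By \eqref{eq:mf}, $X_r\ge1$ at $\beta_c$.

The quantity $Z_r$ measures the interaction between clusters, as in \cite{HI}. Indeed, the Harris inequality gives $\Pi_r(0,x)\ge\chi_r^2-\E_r[|K_0|^2\one\{x\in K_0\}]$. For almost every $r$, the function $\partial_rJ_r(0,\cdot)$ is constant on $B_r\setminus\{0\}$ and zero elsewhere. So \eqref{eq:russo} gives $\chi_r'\ge|t_r'|\,(\chi_r^2-C_4r^{-d}m_3(r))$ for a constant $C_4$. Equivalently, while $\chi_r$ is finite,
\begin{equation}\label{eq:ODE}
X_r'\ge\frac{|t_r'|}{t_r}\,\big(X_r^2-X_r-C_4Z_r\big)\qquad\text{for almost every }r .
\end{equation}

The next lemma shows that for \eqref{eq:CL} it suffices to keep $X_r$ close to $1$.

\begin{lemma}\label{lem:exp}
There exists $\kappa_1\in(0,\frac12)$ such that for each $r_0\ge r_1$ there is a constant $D$ with the following property. If $X_r\le1+\kappa_1$ on $[r_0,R]$, then $\chi_r\big(\frac1{Dr}\big)\le2/t_r$ on $[r_0,R]$.
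\end{lemma}

\begin{proof}
Since $\alpha\le\frac{11}6$, we can fix $M\ge2$ with $8M^{-2}t_r\le t_{Mr}$ for all $r$. Put $\kappa_1=M^{-2}$. By \eqref{eq:crude}, the claim holds for $r\le Mr_0$ if $D\ge M$ is large enough.

Suppose it holds at $r$, and let $\lambda=1/(DMr)$. From $\cosh(z/M)\le1+M^{-2}\cosh z$ we get $\chi_r(\lambda)\le(1+3M^{-2})/t_r$. The weights $\Delta=\beta(J_{Mr}-J_r)$ have range at most $Mr$, so $\sum_x\Delta(0,x)e^{\lambda x_i}\le(1+M^{-2})(t_r-t_{Mr})$. The second bound in \eqref{eq:res} now gives
\[
\frac1{\chi_{Mr}(\lambda)}\ge\frac{t_r}{1+3M^{-2}}-(1+M^{-2})(t_r-t_{Mr})\ge t_{Mr}-4M^{-2}t_r\ge\frac{t_{Mr}}2 .
\]
This is the claim at $Mr$.
\end{proof}

To compare two scales $r\le R$, we call the clusters at scale $r$ \emph{blobs}. The configuration at scale $R$ arises by adding new edges with weights $\Delta=\beta(J_R-J_r)$, where $|\Delta|\le t_r$. The blobs and the new edges form the \emph{blob graph}. Say that $x$ is \emph{linked} to $z$ if $x=z$, or if some self-avoiding open path from $x$ to $z$ ends with a new edge. By the BK inequality, the probability of this event, summed over either $x$ or $z$, is at most
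\[
\Gamma:=1+t_r\chi_R\le(1+X_R)\,t_r/t_R .
\]

\begin{lemma}\label{lem:third}
There is a constant $C_5\ge1$ such that for $r\le R$,
\[
Z_R\le C_5\,(1+X_R)^5\Big(\frac Rr\Big)^{3\alpha-d}\Big(\frac rR\,Z_r+Y_r\Big).
\]
\end{lemma}

\begin{proof}
Suppose that $x_0=0,x_1,x_2,x_3$ are connected at scale $R$. Attach a separate leaf to the blob of each $x_i$, and take a minimal tree in the blob graph containing the four leaves. It has either one vertex of degree four or two vertices of degree three.

In the first case there are $z_0,\dots,z_3$, connected at scale $r$, with $x_i$ linked to $z_i$, and these five events occur disjointly. In the second case there are two triples, each connected at scale $r$. Two of the $x_i$ are linked to two points of each triple. The two remaining points are joined by a path whose first and last edges are new. Again all events occur disjointly. The last path contributes at most $t_r+t_r^2\chi_R=t_r\Gamma$, and the $x_i$ can be paired in three ways. The BK inequality gives
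\[
m_3(R)\le\Gamma^4m_3(r)+3\,\Gamma^5\,t_r\,m_2(r)^2 .
\]
Multiply by $t_R^2R^{-d}$, and use $t_r/t_R\le C(R/r)^\alpha$ and $\alpha\ge1$.
\end{proof}

We now fix the constants
\[
C_6=3^5C_5,\qquad\kappa=\kappa_1\wedge\frac1{24C_6},\qquad Z_*=\frac\kappa{2C_4},
\]
and put $n_r=m_3(r)/m_2(r)$. The next lemma says that clusters smaller than $n_r$ contribute little to $\chi_R$ when $R$ is much larger than $r$.

\begin{lemma}\label{lem:small}
Suppose $X_r\le1+\kappa$ and $Y_r\ge6\kappa Z_r$. Then $n_r^2\ge c\,Y_r\,r^{d+\alpha}$, and
\[
\E_R\big[|K_0|\wedge n_r\big]\le\frac2{\kappa t_r}\qquad\text{for all }R\ge r\text{ with }\chi_R<\infty .
\]
\end{lemma}

\begin{proof}
The first claim follows from $n_r\ge m_2(r)/\chi_r\ge t_rm_2(r)/2$.

Let $\Phi_r(z)=\E_r[1-e^{-z|K_0|}]$. This is the probability that $K_0$ contains a green vertex, when vertices are green independently with probability $1-e^{-z}$. Condition on the blob $S$ of the origin, and let $V$ be the set of vertices connected to a green vertex off $S$ at scale $R$. The conditional probability that $0$ reaches no green vertex at scale $R$ is
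\[
e^{-z|S|}\,\E\exp\Big(-\sum_{x\in S,\,v\in V}\Delta(x,v)\Big)\ge\exp\big(-|S|(z+t_r\Phi_R(z))\big),
\]
by Jensen's inequality. We obtain the following integrated form of an inequality from \cite{AB}:
\begin{equation}\label{eq:ghost}
\Phi_R(z)\le\Phi_r\big(z+t_r\Phi_R(z)\big).
\end{equation}
Put $z_0=1/n_r$. Since $1-e^{-x}\le x-x^2/2+x^3/6$,
\[
t_r\Phi_r(z_0)\le z_0\Big(X_r-\frac{Y_r}{3Z_r}\Big)\le(1-\kappa)z_0 .
\]
By \eqref{eq:ghost}, the function $z\mapsto z+t_r\Phi_R(z)$ therefore cannot equal $z_0$ for $z<\kappa z_0$. It is continuous and vanishes at $0$, so $t_r\Phi_R(\kappa z_0)\le z_0$. Finally, $\Phi_R(\kappa z_0)\ge\kappa\Phi_R(z_0)\ge\frac12\kappa z_0\,\E_R[|K_0|\wedge n_r]$.
\end{proof}

\begin{lemma}\label{lem:entry}
At $(\alpha,\beta)=(\alpha_0,\beta_0)$ we have $Z_r\to0$ as $r\to\infty$.
\end{lemma}

\begin{proof}
We use Theorem \ref{thm:H}(b). Since $J_r\le(1-r^{-d-\alpha})J$, the value $\chi_r$ is finite. By \eqref{eq:CL}, $\E_r|K_0\setminus B_{Mr}|\le CM^{-2}\chi_r$ for every $M$. The two-point estimate then gives $\chi_r\le Cr^{d/3}$. So $X_r$ is bounded, and by \eqref{eq:tree} so is $Z_r$.

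Next, $\sum_{x,y\in B_n}\pc(x,y\in K_0)=o(n^d)$. Indeed, the triples $0,x,y$ with two points at distance at most $\sqrt n$ contribute $O(n^{2d/3})$, and the others contribute $O(n^d/\sqrt{\log n})$. For fixed $M$, we use \eqref{eq:tree} when $x$ or $y$ lies outside $B_{Mr}$ and obtain
\[
m_2(r)\le o(r^d)+4\chi_r^2\,\E_r|K_0\setminus B_{Mr/2}|\le\big(o(1)+CM^{-2}\big)r^d .
\]
Hence $Y_r\to0$. Lemma \ref{lem:third} with $R=Mr$ now gives $\limsup Z_R\le C/M$ for every $M$.
\end{proof}

\subsection{An improved tree-graph inequality}

When $\alpha>d/3$, Lemma \ref{lem:third} allows $Z_r$ to grow slowly. We show that it cannot reach $Z_*$. To get there it would have to stay of order $Z_*$ for many scales, and the tree-graph inequality would then be very wasteful. The idea that persistent interaction causes such a loss goes back to Hutchcroft's treatment of the critical dimension \cite{HIII}.

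Fix $r_0\ge r_1$. We call $[r,R]\subset[r_0,\infty)$ an \emph{interacting interval} if
\[
X_\rho\le1+\kappa\quad\text{for }\rho\in[r_0,R],\qquad Z_\rho\le Z_*\ \text{ and }\ Y_\rho\ge6\kappa Z_*\quad\text{for }\rho\in[r,R].
\]
In this subsection, $o(1)$ denotes a quantity that tends to $0$ as $R/r\to\infty$, at a rate depending only on $d$, the norm and $r_0$. For finite $S\subset\Z^d$, let $\E^S$ and $\Pi_R^S$ refer to the model with the vertices of $S$ deleted. Conditioning on one of the two clusters shows that $\Pi^S_R\le\chi_R^2$.

\begin{lemma}\label{lem:avoid}
Let $[r,R]$ be an interacting interval, and let $\rho_0=\sqrt{rR}$. Then $\Pi^S_R(v,v')\le o(1)\,t_R^{-2}$, uniformly in $S$ and in $v,v'\notin S$ with $\|v-v'\|\le3\rho_0$.
\end{lemma}

\begin{proof}
Use the Poisson coupling on $\Z^d\setminus S$, with the scale as time. Let $K_v(\rho)$ be the cluster of $v$ at time $\rho$, and set
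\[
U=|K_v(R)|\,|K_{v'}(R)|\,\one\{v'\notin K_v(R)\},\qquad
\mathcal H=\int_r^R\ \sum_{x\in K_v(\rho),\ y\in K_{v'}(\rho)}\beta\,\partial_\rho J_\rho(x,y)\,d\rho .
\]
Thus $\Pi_R^S(v,v')=\E^SU$. We first claim that
\begin{equation}\label{eq:hazard}
\E^S[U\mathcal H]\le\chi_R^2 .
\end{equation}
Fix $b,b'$, and take a configuration in which $v\con b$, $v'\con b'$ and $v\ncon v'$ at time $R$. Add one arrival, at a time $\rho$, of an edge between $K_v(\rho)$ and $K_{v'}(\rho)$. In the new configuration, $\{v\con b\}$ and $\{v'\con b'\}$ occur disjointly, and the added arrival is the one that first connects $v$ to $v'$. A configuration has at most one such arrival. By the Mecke formula and the BK inequality, the pair $b,b'$ contributes at most $\tau_R(v,b)\tau_R(v',b')$ to $\E^S[U\mathcal H]$. This proves \eqref{eq:hazard}.

It remains to show that $\mathcal H$ is usually large. Fix $M\ge1$, assume $R/r\ge M^2$, and let $\rho_0\le\rho\le R/(10M)$. Call $v$ \emph{thin at $\rho$} if $K_v(\rho)$ has fewer than $n_{\rho/M}$ vertices in $v+B_{M\rho}$. In that case
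\[
|K_v(\rho)|\le\big(|K_v(\rho)|\wedge n_{\rho/M}\big)+|K_v(\rho)\setminus(v+B_{M\rho})| .
\]
The right side is increasing in the configuration, so its expectation only grows if we restore $S$. Given $K_v(\rho)$, the expectation of $|K_v(R)|$ is at most $(1+t_\rho\chi_R)|K_v(\rho)|$. Given the whole history of $K_v$, the expectation of $U$ is at most $\chi_R|K_v(R)|$. Lemmas \ref{lem:small} and \ref{lem:exp}, together with \eqref{eq:tail}, therefore give
\begin{equation}\label{eq:thin}
\E^S\big[U\one\{v\text{ thin at }\rho\}\big]\le\chi_R(1+t_\rho\chi_R)\Big(\frac2{\kappa\,t_{\rho/M}}+\frac{4d}{t_\rho}e^{-cM/D}\Big)\le\frac{\zeta(M)}{t_R^2},
\end{equation}
where $\zeta(M)\to0$ as $M\to\infty$. The same holds for $v'$.

Suppose $U>0$ and neither vertex is thin at $\rho$. Then there are at least $n_{\rho/M}^2$ pairs in $K_v(\rho)\times K_{v'}(\rho)$ at distance at most $5M\rho$. By Lemma \ref{lem:small}, the times in $[5M\rho,10M\rho]$ contribute to $\mathcal H$ at least
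\[
\beta\,n_{\rho/M}^2\big((5M\rho)^{-d-\alpha}-(10M\rho)^{-d-\alpha}\big)\ge c(M)>0 .
\]
Apply this to all scales $\rho=2^i\rho_0\le R/(10M)$ with $i\ge0$, and let $I$ be their number. On $\{U>0\}$ we get
\[
I\le\frac{\mathcal H}{c(M)}+\sum_i\big(\one\{v\text{ thin at }2^i\rho_0\}+\one\{v'\text{ thin at }2^i\rho_0\}\big).
\]
Multiply by $U$ and use \eqref{eq:hazard} and \eqref{eq:thin}. This gives $t_R^2\,\E^SU\le\frac4{c(M)I}+2\zeta(M)$. Since $I\to\infty$ as $R/r\to\infty$ and $M$ is arbitrary, the lemma follows.
\end{proof}

\begin{lemma}\label{lem:gain}
If $[r,R]$ is an interacting interval, then $Y_R\le o(1)\,(R/r)^{3\alpha-d}\,Y_r$.
\end{lemma}

\begin{proof}
It suffices to show that $m_2(R)\le o(1)(t_r/t_R)^3m_2(r)$. We use the last-pivotal decomposition of \cite{AB}, in the blob graph.

Suppose $b,b'\in K_0$ at scale $R$. Consider the blobs that lie on every path from $0$ to $b$ and on every path from $0$ to $b'$. The blob of $0$ is one of them. Let $S$ be the last one. If $b,b'\notin S$, then no other blob separates $S$ from $\{b,b'\}$. Menger's theorem then gives paths in the blob graph from $S$ to the blobs of $b$ and $b'$ that share only $S$.

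If $S$ contains one of $0,b,b'$, the other two are linked to vertices of $S$, disjointly from each other and from the connections inside $S$. These cases contribute at most $3\Gamma^2m_2(r)\le27(t_r/t_R)^2m_2(r)$ to $m_2(R)$.

Otherwise there are three distinct open new edges $\{x_i,v_i\}$, with $x_i\in S$ and $v_i\notin S$, such that the following holds off $S$: the cluster of $v_1$ contains $0$ but neither $v_2$ nor $v_3$, and $\{v_2\con b\}$ and $\{v_3\con b'\}$ occur disjointly. The event that $S$ is a blob, the new edges leaving $S$, and the configuration off $S$ are independent. Condition on the cluster of $v_1$ off $S$, and use the BK inequality to split off the factor $\tau_R(v_3,b')$. The sum over $x_3,v_3,b'$ is then at most $|S|t_r\chi_R$. Finally, translate by $-x_1$, so that the sum over $x_1$ counts the vertices in the cluster of $v_1$. These cases thus contribute at most
\begin{equation}\label{eq:main}
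t_r\chi_R\;\E_r\Big[|K_0|\sum_{x\in K_0}\ \sum_{v,v'\notin K_0}\Delta(0,v)\,\Delta(x,v')\,\Pi_R^{K_0}(v,v')\Big].
\end{equation}

By Lemma \ref{lem:avoid}, the terms with $\|v\|,\|x\|,\|v'-x\|\le\rho_0$ contribute $o(1)(t_r/t_R)^3m_2(r)$ to \eqref{eq:main}. In the other terms we use $\Pi_R^{K_0}\le\chi_R^2$ and $\sum_{\|v\|>\rho_0}\Delta(0,v)\le t_{\rho_0}$. They contribute at most
\[
(t_r\chi_R)^3\Big(\frac{2t_{\rho_0}}{t_r}\,m_2(r)+\E_r\big[|K_0|\,|K_0\setminus B_{\rho_0}|\big]\Big).
\]
Here $t_r\chi_R\le2t_r/t_R$ and $t_{\rho_0}/t_r=o(1)$. By Cauchy--Schwarz, Lemma \ref{lem:exp} and \eqref{eq:tail},
\[
\E_r\big[|K_0|\,|K_0\setminus B_{\rho_0}|\big]^2\le m_3(r)\,\E_r|K_0\setminus B_{\rho_0}|\le o(1)\,\frac{m_3(r)}{t_r}=o(1)\,\frac{Z_r}{Y_r}\,m_2(r)^2 .
\]
Since $Z_r/Y_r\le1/(6\kappa)$, the proof is complete.
\end{proof}

\begin{lemma}\label{lem:barrier}
There exists $Q=Q(r_0)>1$ with the following property. If $Q^{3\alpha-d}\le2$, $X_r\le1+\kappa$ for all $r\ge r_0$, and $Z_r<Z_*$ on $[r_0,Qr_0]$, then $Z_r<Z_*$ for all $r\ge r_0$.
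\end{lemma}

\begin{proof}
Otherwise, by continuity, there is a first $R_*>Qr_0$ with $Z_{R_*}=Z_*$. Put $r=R_*/Q$ and $R=R_*/(4C_6)$. For $\rho\in[r,R]$, Lemma \ref{lem:third} gives
\[
Z_*\le2C_6\Big(\frac{Z_*}{4C_6}+Y_\rho\Big),\qquad\text{so}\qquad Y_\rho\ge\frac{Z_*}{4C_6}\ge6\kappa Z_* .
\]
Thus $[r,R]$ is an interacting interval. As $Y_r\le X_rZ_r\le2Z_*$, Lemma \ref{lem:gain} yields $6\kappa Z_*\le Y_R\le o(1)Z_*$. This is false if $Q$ is large enough.
\end{proof}

\subsection{The proofs of Theorems \ref{thm:delta}, \ref{thm:eta} and \ref{thm:triangle}}

\begin{proposition}\label{prop:twopoint}
Suppose that \eqref{eq:J} holds with $\alpha<2$ and that $\nabla(0)<\infty$. Then there exists $c>0$ with $\sum_{x\in B_n}\tau(x)\ge cn^\alpha$ for all $n\ge1$.
\end{proposition}

\begin{proof}
We use the notation of Section \ref{sec:wall}. Since $\alpha<2$, we can choose $q\ge2$ with $C_3q\le q^{2/\alpha}$. Let $s_j=t_0(q)q^{-2j}$. Lemma \ref{lem:exit} gives
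\[
s_{j+1}^{1/\alpha}L(s_{j+1})\le\max\big\{s_j^{1/\alpha}L(s_j),\,C_3q\big\},
\]
so $L(s_j)\le Cs_j^{-1/\alpha}$ for all $j$. By \eqref{eq:tail} and \eqref{eq:A}, there is a constant $C'$ such that $n\ge C's_j^{-1/\alpha}$ implies
\[
\sum_{x\in B_n}\tau(x)\ge\sum_{x\in B_n}\tau_{s_j}(0,x)\ge\frac{\chi_{s_j}}2\ge\frac1{2As_j}.
\]
For large $n$, take the largest such $j$. For the remaining $n$, use $\tau(0)=1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:eta}]
If the theorem fails, there are $0<b<b'<\alpha\wedge\frac d3\wedge2$ with $\tau(x)\le C\|x\|^{b-d}$ for all $x\ne0$. Since $b<d/3$, we have $\tau\in\ell^{3/2}$. Young's inequality gives $\nabla(0)\le\|\tau\|_{3/2}^3<\infty$. Condition \eqref{eq:J} also holds with $b'$ in place of $\alpha$. So Proposition \ref{prop:twopoint} gives $cn^{b'}\le\sum_{x\in B_n}\tau(x)\le Cn^b$ for all $n$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:triangle}]
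Suppose $\nabla(0)<\infty$. Condition \eqref{eq:J} holds with the exponent $d/3<2$, so Proposition \ref{prop:twopoint} gives
\[
\sum_{x\in B_{3n}}\nabla(x)\ge\Big(\sum_{x\in B_n}\tau(x)\Big)^3\ge c^3n^d .
\]
But $\nabla(x)\to0$ as $x\to\infty$, so the left side is $o(n^d)$.
\end{proof}

Theorem \ref{thm:delta} follows from Theorem \ref{thm:H}(a) and the last proposition. We locate the critical point by a shooting argument of the kind introduced by Bleher and Sinai \cite{BS}.

\begin{proposition}\label{prop:CL}
Let $d\in\{3,4,5\}$ and $J(x,y)=\|x-y\|^{-d-\alpha}$. There exists $\eps>0$ such that \eqref{eq:CL} holds for $\frac d3\le\alpha<\frac d3+\eps$.
\end{proposition}

\begin{proof}
We use the notation of Section \ref{sec:moments}. By Lemma \ref{lem:entry}, choose $r_0$ such that $Z_r<Z_*$ for all $r\ge r_0$ at $(\alpha_0,\beta_0)$. Let $Q=Q(r_0)$. By continuity and monotonicity in $\beta$, there are $\beta_1\in(\beta_0,\beta_0+1)$ and $\eps\in(0,\frac16)$ such that $Q^{3\eps}\le2$ and
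\begin{equation}\label{eq:start}
Z_r<Z_*\qquad\text{for all }r\in[r_0,Qr_0],\ \alpha\in[\alpha_0,\alpha_0+\eps),\ \beta\le\beta_1 .
\end{equation}
Call $(\alpha,\beta)$ \emph{admissible} if $X_r\le1+\kappa$ for all $r\ge r_0$. By lower semicontinuity, this is a closed condition. It is preserved when $\beta$ decreases. It holds at $\beta_-$, where $t_r\le\frac12$ and $\chi_r\le2$.

We first show that $(\alpha_0,\beta_1)$ is not admissible. At these parameters let $\vartheta=\p_{\beta_1}(|K_0|=\infty)>0$ and $n=1/(t_r\vartheta)$. If the blob of $0$ at scale $r$ is finite and $K_0$ is infinite, then a new edge joins this blob to an infinite cluster off it. A union bound gives $\vartheta\le\E_r[1\wedge t_r\vartheta|K_0|]$, that is, $t_r\E_r[|K_0|\wedge n]\ge1$. Hence
\[
X_r\ge1+t_r\,\E_{\beta_0,r}\big[(|K_0|-n)^+\big]\ge1+t_r\,\E_{\beta_0,r}|K_0|-t_r\,\E_{\beta_0}\big[|K_0|\wedge n\big].
\]
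The middle term on the right is at least $1$ by \eqref{eq:mf}. The last term tends to $0$ as $r\to\infty$, because $K_0$ is almost surely finite at $\beta_0$ \cite{Berger}. So $\liminf X_r\ge2>1+\kappa$. After decreasing $\eps$, we may therefore assume that $(\alpha,\beta_1)$ is not admissible for any $\alpha\in[\alpha_0,\alpha_0+\eps)$.

Fix such an $\alpha$, and let $\beta_*\in[\beta_-,\beta_1)$ be the largest admissible value of $\beta$. By \eqref{eq:start} and Lemma \ref{lem:barrier}, at $\beta_*$ we have $Z_r<Z_*$ for all $r\ge r_0$. If $X_r=1+\kappa$ for some $r\ge r_0$, then $X_r^2-X_r-C_4Z_r\ge\kappa/2$. By \eqref{eq:ODE}, $X$ would then exceed $1+\kappa$ just after $r$. So at $\beta_*$ we have $X_r<1+\kappa$ for all $r\ge r_0$.

Suppose $\beta_*<\beta_c$. Then $X_r\le t_r\E_\beta|K_0|\to0$ as $r\to\infty$, uniformly for $\beta$ near $\beta_*$. On a bounded interval of scales, the strict inequality $X_r<1+\kappa$ survives a small increase of $\beta$. Thus some $\beta>\beta_*$ is admissible, a contradiction.

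Therefore $\beta_c\le\beta_*$, and $(\alpha,\beta_c)$ is admissible. At $\beta_c$, Lemma \ref{lem:exp} and \eqref{eq:mf} give
\[
\chi_r\Big(\frac1{Dr}\Big)\le\frac2{t_r}\le2\chi_r\qquad\text{for all }r\ge r_0 .
\]
This implies \eqref{eq:CL} for $r\ge r_0$. For $1\le r\le r_0$, the left side of \eqref{eq:CL} is at most its value at $r_0$, while $r^p\,\E_{\beta_c,r}|K_0|\ge1$.
\end{proof}

\end{document}
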